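\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\B}{\mathrm{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\Fit}{\mathrm{Fit}}
\newcommand{\STAT}{\mathrm{STAT}}

\title{Agnostic Manifold Testing:\\ Tractability Costs a Factor Two in Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the complexity of deciding whether an arbitrary distribution on the unit ball of $\R^n$ lies, in mean square, near a $d$-dimensional submanifold of bounded volume and reach. This is the test of Fefferman, Mitter and Narayanan, whose algorithm takes exponential time. We give a polynomial-time statistical query algorithm that loses only constant factors in error, volume and reach, provided that the fitted manifold may have dimension $2d$. For curves and surfaces, no extra dimension is needed. Conversely, for every $d\ge4$ and every constant slack, the test is NP-hard, and it stays so when the fitted manifold may have any dimension up to $2d-3-\log_2 d$. The algorithm rests on a semidefinite relaxation of the reach. The lower bound encodes Label Cover in Stiefel--Whitney numbers.
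\end{abstract}

\tableofcontents

\section{Introduction}

Manifold learning assumes that data in $\R^n$ have only $d\ll n$ degrees of freedom. Its efficient algorithms usually assume much more: the data cover a manifold evenly, and the noise has a prescribed form. This paper asks what can be computed when nothing is assumed about the data.

\subsection{Context}

\paragraph{Geometric Inference under Noise.}
Manifold estimation from clean samples is well understood~\cite{GPVW,AL18,AL19}. Aamari and Knop~\cite{AK} showed that it remains efficient when the learner only sees adversarially perturbed averages, that is, in the statistical query (SQ) framework~\cite{Kearns}. This gave them local privacy and tolerance to any known clutter distribution. They point out that tractable estimators need either vanishing noise or a specific noise law. Their own model requires the signal to lie exactly on a manifold, with a Lipschitz density bounded from below. Gaussian noise is treated in~\cite{FILN19,FILN23,LY}, again for a signal spread over the whole manifold.

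\paragraph{Testing the Manifold Hypothesis.}
The assumption-free problem was posed by Fefferman, Mitter and Narayanan~\cite{FMN}. Given an arbitrary distribution $D$, one must decide, up to constant factors, whether some $d$-manifold of volume at most $V$ and reach at least $\rho$ has mean squared distance at most $\eps$ to $D$. They solve this with a number $N$ of samples that does not depend on $n$, and with $\exp(C(V/\rho^d)N\log(1/\rho))$ operations. The exponential comes from an exhaustive search over arrangements of approximate tangent planes. An analogous test for algebraic varieties is studied in~\cite{Tamai}. We know of no published polynomial-time algorithm or hardness result for the test of~\cite{FMN}.

\paragraph{Geometric Whitney Problems.}
When a set is close to a full $d$-disc around each of its points, a nearby manifold can be built efficiently~\cite{FIKLN}. Arbitrary data need not determine tangent planes. O'Neill~\cite{ONeill} showed that a topological condition then enters the question of whether a compact set lies on a $d$-manifold. We measure the computational cost of such obstructions, and the number of extra dimensions that removes them.

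\subsection{Contribution}

\subsubsection{Main Results}
Let $\Fit(d,d',C)$ be the following problem (Definition~\ref{def:fit}). Accept if some $d$-manifold fits $D$ with the prescribed error, volume and reach. Reject if no $d'$-manifold does, even after relaxing these three quantities by a factor $C$. The test of~\cite{FMN} is the case $d'=d$; see Remark~\ref{rk:fmn} for the conventions.

\paragraph{Upper Bounds.}
Theorem~\ref{thm:upper} solves $\Fit(d,2d,C_d)$ for every $d$, and $\Fit(d,d,C_d)$ for $d\le2$, in time polynomial in $n$, $V/\rho^d$, $1/\rho$ and $1/\eps$. The constant $C_d$ depends on $d$ only. The algorithm uses two rounds of queries to an adversarial oracle, so it also runs on samples and under local differential privacy. As in~\cite{FMN}, it certifies that a manifold exists and does not output it.

\paragraph{Lower Bounds.}
Let $\nu(k)$ be the number of ones in the binary expansion of $k$. Theorem~\ref{thm:lower} shows that $\Fit(d,d',C)$ is NP-hard for every constant $C$, every $d\ge4$, and
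\[
d\le d'\le 2d-3-\nu(d-2).
\]
This range always contains $d'=d$, and it reaches $2d-4$ when $d-2$ is a power of two. Hardness holds with $\rho$ and $\eps$ constant. Hence, unless $\mathrm{NP}\subseteq\mathrm{BPP}$, the least dimension $d'$ for which the test is tractable is $2d-O(\log d)$. Among the problems with $d'=d$, only $d=3$ is left open.

\subsubsection{Relaxation and Rounding}
Federer's criterion for the reach is convex in the tangent projectors, except for their rank. We replace the rank by the trace, as is classical for eigenvalue problems~\cite{OW}, and give each data point an error budget. The volume is controlled by facility location constraints~\cite{LV}. The resulting semidefinite program replaces the exhaustive search of~\cite{FMN}.

To round it, we use Whitney's method~\cite{Whitney} to build a map $G$ that vanishes on a thinned copy of the data and whose differential has corank at most $d$ there. Adding $2d$ variables turns $G$ into a submersion, in the way one stabilizes a family of Fredholm operators~\cite{Atiyah}. Its zero set is then closed up by doubling. Both steps need a transversality estimate that is uniform in the size of the data. We get it from local perturbations in the spirit of Donaldson~\cite{Donaldson}, selected by the Lov\'asz local lemma~\cite{EL}.

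\subsubsection{Lower Bound Techniques}
The test needs only polynomially many queries (Remark~\ref{rk:queries}), so query lower bounds such as those of~\cite{AK} cannot detect its hardness. We instead place most of the data on a manifold $X$ of dimension less than $d$. Thin markers prescribe extra tangent directions along submanifolds of $X$. A manifold fitting the data defines a normal bundle over $X$, and the Stiefel--Whitney numbers of this bundle assign a bit to each marker. Cobordisms force these bits to form polynomials of low degree, which we decode into a labeling.

The decoding adapts the noisy dictatorship test of Gopalan, Khot and Saket~\cite{GKS}. Bundles and cohomology operations were used for undecidability results in~\cite{CKMVW,MW}. The function $\nu$ arises from products of projective spaces, as in the immersion problem~\cite{Cohen}.

\section{Preliminaries}

Unless stated otherwise, $c,C>0$ denote constants that depend on $d$ only and may change from line to line. Matrices and differentials carry the operator norm. We write $\B(x,t)$ for a closed ball and $\dd(x,S)$ for the distance to a set. We identify $\R^n$ with a coordinate subspace of $\R^{n'}$ for $n'\ge n$, and assume $n>d$ by adding coordinates.

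\subsection{Statistical Query Framework}
Let $D$ be a probability distribution on $\B(0,1)\subseteq\R^n$. A $\STAT(\tau)$ oracle answers a query $g:\R^n\to[-1,1]$ with any number within $\tau$ of $\mathbb E_D[g]$. The running time of an SQ algorithm counts its arithmetic operations, its random draws, and the cost of evaluating each query at a point. Such an algorithm can be simulated on samples, and under local privacy, with polynomial overhead~\cite{Kearns,KLNRS}.

\subsection{Manifold Regularity}
A \emph{manifold} is a nonempty compact $\mathcal C^2$ submanifold of some $\R^{n'}$, without boundary and not necessarily connected. Its \emph{reach} is the supremum of the $t$ such that every point within $t$ of it has a unique nearest point on it. We use the following standard facts, in which $\Pi_p$ is the orthogonal projector onto $T_pM$.

\begin{lemma}\label{lem:reach}
A $d$-manifold $M$ has reach at least $\rho$ if and only if
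\begin{equation}\label{eq:federer}
\dd(p'-p,T_pM)\le\norm{p'-p}^2/(2\rho)\qquad\text{for all }p,p'\in M.
\end{equation}
In that case the nearest point map $\pi_M$ is continuous on $\{\dd(\cdot,M)<\rho\}$, and for $p,p'\in M$:
\begin{enumerate}[label=(\roman*)]
\item $\norm{\Pi_p-\Pi_{p'}}\le\norm{p-p'}/\rho$;
\item $\dd(p+v,M)\le\norm v^2/(2\rho)$ for all $v\in T_pM$;
\item for $t\le\rho/4$, the volume of $M\cap\B(p,t)$ lies between $ct^d$ and $Ct^d$. In particular, $M$ is covered by $C\,\mathrm{vol}(M)\,t^{-d}$ balls of radius $t$.
\end{enumerate}
\end{lemma}

The first assertions are~\cite[Theorems 4.8 and 4.18]{Federer}. Item (i) follows from~\cite[Corollary 3]{BLW}. Item (ii) holds because geodesics have acceleration at most $1/\rho$~\cite[Proposition 6.1]{NSW}. For (iii), see~\cite[Propositions 8.6 and 8.7]{AL18}.

\subsection{The Testing Problem}
Let $\cM^d(V,\rho)$ be the class of $d$-manifolds with volume at most $V$ and reach at least $\rho$. For a set $S$, let $\cL(S,D)=\mathbb E_{x\sim D}[\dd(x,S)^2]$.

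\begin{definition}\label{def:fit}
In $\Fit(d,d',C)$, one is given $\rho,\eps\in(0,1]$, $V\ge\rho^d$, and access to $D$. One must
\begin{itemize}
\item accept if $\cL(M,D)\le\eps$ for some $M\in\cM^d(V,\rho)$;
\item reject if $\cL(M',D)>C\eps$ for all $M'\in\cM^{d'}(CV\rho^{d'-d},\rho/C)$.
\end{itemize}
\end{definition}
The factor $\rho^{d'-d}$ makes the two volume bounds allow the same number of patches of radius $\rho$, up to a constant.

\begin{remark}\label{rk:fmn}
In~\cite{FMN}, manifolds lie in the unit ball of a Hilbert space. Infinite dimension changes nothing. Indeed, the unit secants of a compact submanifold form a precompact set, so by~\eqref{eq:federer} its projection to a large $\R^{n'}$ has nearly the same reach, and no larger volume or loss. The manifolds in our lower bound lie in the unit ball, so that bound applies to their problem verbatim. The manifolds certified by our algorithm are only guaranteed to lie in $\B(0,1+2\rho)$.
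\end{remark}

\section{Semidefinite Relaxation}\label{sec:sdp}

This section is purely geometric, and we rescale so that $\rho=1$. Let $x_1,\dots,x_N\in\R^n$ be distinct points with weights $w_i\ge0$, and let $\delta_{ij}=\norm{x_i-x_j}$. Put
\[
\kappa=\frac1{2400(d+1)}.
\]
Fix $K=CV\ge2$ such that every manifold in $\cM^d(V,1)$ is covered by $K$ balls of radius $\kappa$.

The unknowns are numbers $r_i,u_j,z_{ij}\ge0$ and symmetric $n\times n$ matrices $P_i$ with $0\preceq P_i\preceq I$ and $\operatorname{tr}P_i\le d$. We minimize $\sum_iw_ir_i^2$ subject to the following constraints, for all $i,j$:
\begin{gather}
\norm{(I-P_i)(x_j-x_i)}\le\delta_{ij}^2+2(r_i+r_j),\label{eq:c1}\\
\norm{P_i-P_j}\le\delta_{ij}+r_i+r_j,\label{eq:c2}\\
\sum_ju_j\le K,\qquad z_{ij}\le u_j,\qquad\sum_jz_{ij}=1,\qquad\sum_jz_{ij}\delta_{ij}\le2r_i+2\kappa.\label{eq:c3}
\end{gather}
This is a semidefinite program of polynomial size.

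\begin{theorem}[Properties of the Relaxation]\label{thm:sdp}
Let $d'=2d$, or let $d'=d\le2$.
\begin{enumerate}
\item For every $M\in\cM^d(V,1)$, there is a feasible solution with $r_i=\dd(x_i,M)$ for all $i$.
\item For every feasible solution, there is $M'\in\cM^{d'}(CV,1/C)$, contained in the $2$-neighborhood of the points, such that $\dd(x_i,M')\le Cr_i$ for all $i$.
\end{enumerate}
\end{theorem}

The second item relies on three lemmas, proved in Appendix~\ref{app:round}. Fix a feasible solution, and write $P_y=P_i$ when $y=x_i$. The first lemma selects points on which the constraints hold without error terms.

\begin{lemma}\label{lem:thin}
There is a set $E\subseteq\{x_1,\dots,x_N\}$ such that:
\begin{enumerate}[label=(\roman*)]
\item for each $i$, some $x_j\in E$ has $r_j\le r_i$ and $\delta_{ij}\le\max\{\sqrt{r_i},16r_i\}$;
\item for all $y,z\in E$,
\begin{equation}\label{eq:exact}
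\norm{(I-P_y)(z-y)}\le5\norm{z-y}^2,\qquad\norm{P_y-P_z}\le2\norm{z-y};
\end{equation}
\item for $y\in E$ and $t'\le t\le100\kappa$, every $t'$-separated subset of $E\cap\B(y,t)$ has at most $(Ct/t')^d$ points;
\item for $t\le\kappa$, every $t$-separated subset of $E$ has at most $CKt^{-d}$ points.
\end{enumerate}
\end{lemma}

Call $M_0\subseteq\R^{n'}$ a \emph{$k$-germ around $E$} if for each $y\in E$ there is a smooth map $F_y:\B(y,c)\to\R^{n'-k}$ such that
\[
M_0\cap\B(y,c)=F_y^{-1}(0)\ni y,\qquad\norm{DF_y},\norm{D^2F_y}\le C,\qquad\norm{DF_y(y)^\top v}\ge c\norm v\ \text{ for all }v.
\]
We refer to the last property by saying that $DF_y(y)$ is \emph{uniformly onto}. The next lemma is the only place where the dimension increases.

\begin{lemma}\label{lem:germ}
There is a $d'$-germ $M_0$ around $E$ such that $\dd(v,T_yM_0)\le C\norm{(I-P_y)v}$ for all $y\in E$ and $v\in\R^n$.
\end{lemma}

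The last lemma removes the boundary.

\begin{lemma}\label{lem:close}
For every $d'$-germ $M_0$ around $E$, some $M'\in\cM^{d'}(CV,1/C)$ lies in the $2$-neighborhood of $E$ and coincides with $M_0$ near each point of $E$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sdp}]
1. Let $p_i\in M$ be a nearest point to $x_i$, and let $P_i$ be the upper left $n\times n$ block of $\Pi_{p_i}$. Then $0\preceq P_i\preceq I$ and $\operatorname{tr}P_i\le d$. Write $R=r_i+r_j$, so that $\norm{p_i-p_j}\le\delta_{ij}+R$. Lemma~\ref{lem:reach}(i) gives~\eqref{eq:c2}.

If $R\le1$, then by~\eqref{eq:federer} the left side of~\eqref{eq:c1} is at most $(\delta_{ij}+R)^2/2+R\le\delta_{ij}^2+2R$. If $R>1$, it is at most $\delta_{ij}\le\delta_{ij}^2+1$.

For~\eqref{eq:c3}, cover $M$ by $K$ balls of radius $\kappa$, and group the indices $i$ according to a ball containing $p_i$. In each group take $j$ with the least $r_j$. Set $u_j=1$, and $z_{ij}=1$ for all $i$ in the group. Set the remaining $u_j$ and $z_{ij}$ to zero. Within a group, $\delta_{ij}\le r_i+2\kappa+r_j\le2r_i+2\kappa$.

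2. Let $M'$ be given by the three lemmas. Fix $i$, and let $y=x_j\in E\subseteq M'$ be as in Lemma~\ref{lem:thin}(i). If $\delta_{ij}\le16r_i$, we are done. Otherwise $\delta_{ij}^2\le r_i$, and~\eqref{eq:c1} gives $\norm{(I-P_y)(x_i-y)}\le5r_i$. By Lemma~\ref{lem:germ}, the projection $v$ of $x_i-y$ onto $T_yM'$ satisfies $\norm{x_i-y-v}\le Cr_i$. Since $\norm v^2\le r_i$, Lemma~\ref{lem:reach}(ii) gives $\dd(y+v,M')\le Cr_i$.
\end{proof}

\section{Quantization with Statistical Queries}

An SQ algorithm sees no data points, so it must first produce some. Hashing as in the private clustering algorithm of Nissim and Stemmer~\cite{NS} does this. We include a proof in Appendix~\ref{app:quant}. Below, $W_2$ is the quadratic Wasserstein distance.

\begin{theorem}[SQ Quantization]\label{thm:quant}
Let $k\ge1$ and $\eps,\alpha\in(0,1]$. There is a randomized two-round SQ algorithm, with running time and inverse tolerance polynomial in $n$, $k$, $1/\eps$ and $\log(2/\alpha)$, that either rejects or outputs a finitely supported distribution $\tilde D$ on $\B(0,1)$ with $W_2(D,\tilde D)^2\le C\eps$. If $\cL(S,D)\le4\eps$ for some set $S$ of $k$ points, it rejects with probability at most $\alpha$.
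\end{theorem}

\section{Manifold Testing with Statistical Queries}

\subsection{Upper Bound}

\begin{theorem}\label{thm:upper}
Let $d'=2d$, or let $d'=d\le2$. There is a constant $C_d$ and a randomized two-round SQ algorithm that solves $\Fit(d,d',C_d)$ for every $D$ and every valid oracle, with probability at least $1-\alpha$. For fixed $d$, its running time and inverse tolerance are polynomial in $n$, $V/\rho^d$, $1/\rho$, $1/\eps$ and $\log(2/\alpha)$.
\end{theorem}

\begin{proof}
Run Theorem~\ref{thm:quant} with $k=\lceil C(V/\rho^d)(1+\rho/\sqrt\eps)^d\rceil$, and reject if it does. Otherwise form the program of Section~\ref{sec:sdp} for $\tilde D$, with all lengths divided by $\rho$. Let $\Lambda$ be its value times $\rho^2$.

We may restrict to $r_i\le C/\rho$. The feasible set then has an explicit relative interior point: $P_i=\frac d{2n}I$, $z_{ij}=1/N$, $u_j=3/(2N)$, and large $r_i$. So the ellipsoid method~\cite{GLS} computes $\Lambda$ within $\eps$ in polynomial time. Accept if the computed value is at most $C_1\eps$, for a large constant $C_1$.

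Distance functions are $1$-Lipschitz, so every set $S$ satisfies
\begin{equation}\label{eq:w2}
\bigl|\cL(S,D)^{1/2}-\cL(S,\tilde D)^{1/2}\bigr|\le W_2(D,\tilde D)\le C\sqrt\eps.
\end{equation}
Suppose that $M\in\cM^d(V,\rho)$ has $\cL(M,D)\le\eps$. By Lemma~\ref{lem:reach}(iii), $M$ is covered by $k$ balls of radius $\sqrt\eps$. Their centers, projected to $\R^n$, have loss at most $4\eps$. So with probability at least $1-\alpha$ we obtain $\tilde D$. Then $\Lambda\le\cL(M,\tilde D)\le C\eps$ by Theorem~\ref{thm:sdp} and~\eqref{eq:w2}, and we accept.

Conversely, suppose that we accept. Theorem~\ref{thm:sdp} gives $M'\in\cM^{d'}(CV\rho^{d'-d},\rho/C)$ with $\cL(M',\tilde D)\le C\Lambda\le C\eps$. By~\eqref{eq:w2}, $\cL(M',D)\le C\eps$.
\end{proof}

\begin{remark}\label{rk:queries}
By~\eqref{eq:w2}, $\tilde D$ also determines a correct answer to $\Fit(d,d,C_d)$. This problem therefore has polynomial query complexity for every $d$.
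\end{remark}

\subsection{Lower Bound}

The next result shows that the factor two in Theorem~\ref{thm:upper} cannot be lowered. It is proved in Appendices~\ref{app:parity} and~\ref{app:hard}.

\begin{theorem}\label{thm:lower}
Let $d\ge4$ and $C_*\ge1$. There are constants $\rho=\rho(d)$ and $\eps=\eps(d,C_*)$ for which the following is NP-hard. Given a finitely supported rational distribution $D$ on the unit ball of $\R^n$ and a number $V=O(n)$, distinguish between:
\begin{description}
\item[Yes:] some $M\in\cM^d(V,\rho)$ contained in the unit ball has $\cL(M,D)\le\eps$;
\item[No:] every manifold $M'$ of dimension at most $2d-3-\nu(d-2)$ and reach at least $\rho/C_*$, whatever its volume, has $\cL(M',D)>C_*\eps$.
\end{description}
\end{theorem}

Since $D$ is explicit, samples and queries can be simulated. So a polynomial-time test of either kind in this range of dimensions would imply $\mathrm{NP}\subseteq\mathrm{BPP}$.

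\section{Further Directions}

Our two bounds on the tractable dimension differ by an additive $O(\log d)$, and they do not decide $\Fit(3,3,C)$. It would be interesting to know whether the exact threshold depends on the binary expansion of $d$, as the immersion dimension does. We have not optimized the constants or the polynomials. Finally, the rounding describes $M'$ as an explicit zero set, up to two uses of the local lemma. A practical fitting algorithm based on it remains to be developed.

\appendix

\section{Proofs of the Properties of the Relaxation}\label{app:round}

\subsection{Thinning}
Let $H_y$ be the span of $d$ leading eigenvectors of $P_y$. The other eigenvalues are at most $d/(d+1)$, so
\begin{equation}\label{eq:H}
\dd(v,H_y)\le(d+1)\norm{(I-P_y)v}\qquad\text{for all }v\in\R^n.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:thin}]
Scan the points by increasing $r_i$. Keep $x_i$ if its distance to every point already kept exceeds $\max\{\sqrt{r_i},16r_i\}$. This gives (i). Two distinct kept points satisfy $r_i,r_j\le\min\{\delta_{ij}^2,\delta_{ij}/16\}$, so (ii) follows from~\eqref{eq:c1} and~\eqref{eq:c2}.

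For $z,z'\in E\cap\B(y,t)$, inequality~\eqref{eq:exact} gives
\begin{equation}\label{eq:flat}
\norm{(I-P_y)(z'-z)}\le\norm{(I-P_z)(z'-z)}+2t\norm{z'-z}\le12t\norm{z'-z}.
\end{equation}
If $t\le100\kappa$, then~\eqref{eq:H} yields $\dd(z'-z,H_y)\le\norm{z'-z}/2$. So the projection onto $H_y$ is $2$-bi-Lipschitz on $E\cap\B(y,t)$, which proves (iii).

By~\eqref{eq:c3} and Markov's inequality, the weights $u_j$ of the points in $\B(x_i,4r_i+4\kappa)$ sum to at least $1/2$. For kept points with $\delta_{ij}>16\kappa$ these balls are disjoint, since their radii sum to at most $\delta_{ij}/2+8\kappa$. Hence $E$ is covered by $2K$ balls of radius $16\kappa$ centered in $E$, and (iv) follows from (iii).
\end{proof}

\subsection{Bump Functions and Local Choices}
For $t\le\kappa$, let $\cN_t$ be a maximal $t$-separated subset of $E$. The \emph{bumps at scale $t$} are the functions $\psi_p(x)=\psi(\norm{x-p}/t)$, $p\in\cN_t$. Here $\psi$ is a fixed smooth function with values in $[0,1]$, equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. The bumps have the following properties:
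\begin{itemize}
\item $\norm{D^m\psi_p}\le Ct^{-m}$ for $m\le2$, in any ambient dimension;
\item at each point within $t$ of $E$, some bump equals $1$;
\item each point lies in the support of at most $C$ bumps, by Lemma~\ref{lem:thin}(iii).
\end{itemize}

We use the Lov\'asz local lemma~\cite{EL} as follows. Attach independent random variables to the points of $\cN_t$. Suppose that each $p\in\cN_t$ has a \emph{bad event} that depends only on the variables attached within distance $6t$ of $p$. By Lemma~\ref{lem:thin}(iii), each bad event is independent of the family of all but $C$ of the others. Hence, if each has probability at most a small constant, some outcome avoids all of them.

\subsection{Whitney Extension}

\begin{lemma}\label{lem:whitney}
Let $(P_y)_{y\in E}$ be matrices of norm at most $1$ that satisfy~\eqref{eq:exact}, possibly with larger constants $C$. There is a smooth map $G$ on the open $\kappa$-neighborhood of $E$ with $\norm{D^2G}\le C$, such that $G(y)=0$ and $DG(y)=I-P_y$ for all $y\in E$.
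\end{lemma}

\begin{proof}
Let $J_y(x)=(I-P_y)(x-y)$. Let $t_k=2^{-k}\kappa$ for $0\le k\le k_1$, where $k_1$ is so large that distinct points of $E$ are more than $10t_{k_1}$ apart. List the bumps at all these scales, from coarse to fine, as $\psi_1,\psi_2,\dots$, with centers $p_1,p_2,\dots$. Put
\[
\phi_a=\psi_a\prod_{b>a}(1-\psi_b),\qquad G=\sum_a\phi_aJ_{p_a}.
\]
On the neighborhood, $\sum_a\phi_a=1-\prod_a(1-\psi_a)=1$.

Fix $x$, let $y$ be a nearest point of $E$, and let $\Delta=\norm{x-y}$. If $\Delta<2t_{k_1}$, then $G=J_y$ near $x$. This gives the values and differentials on $E$.

Otherwise, bumps with $3t_k<\Delta$ vanish near $x$. Moreover, if $t_k>\Delta$, some bump at scale $t_k$ equals $1$ near $x$, so all $\phi_a$ of coarser scales vanish near $x$. Thus only the scales $\Delta/3\le t_k\le2\Delta$ contribute, with at most $C$ bumps in total. For the contributing indices, $\norm{D^m\phi_a(x)}\le C\Delta^{-m}$ and $\norm{p_a-y}\le C\Delta$. By~\eqref{eq:exact},
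\[
\norm{J_{p_a}(x)-J_y(x)}\le\norm{(I-P_{p_a})(y-p_a)}+\Delta\norm{P_{p_a}-P_y}\le C\Delta^2,
\]
and $\norm{DJ_{p_a}-DJ_y}\le C\Delta$. Differentiating $G-J_y=\sum_a\phi_a(J_{p_a}-J_y)$ twice concludes the proof.
\end{proof}

\subsection{Germs of Dimension \texorpdfstring{$2d$}{2d}}

\begin{proof}[Proof of Lemma~\ref{lem:germ} for $d'=2d$]
Use the bumps at scale $\kappa$. For $p\in\cN_\kappa$, let $U_p:\R^d\to H_p$ be an isometry, and let $B_p$ be a $d\times2d$ matrix with independent entries uniform in $[-1,1]$. Set $\Phi(x)=\sum_p\psi_p(x)U_pB_p$. This map and its first two derivatives are bounded by $C$. We claim that for a small constant $\eta$, some outcome satisfies
\begin{equation}\label{eq:onto}
\norm{(I-P_y)v}+\norm{\Phi(y)^\top v}\ge\eta\qquad\text{for all $y\in E$ and all unit $v\in\R^n$.}
\end{equation}

The bad event at $p$ is that~\eqref{eq:onto} fails for some $y\in E\cap\B(p,\kappa)$. Fix an $\eta$-net of this set with at most $C\eta^{-d}$ points. For each net point $y'$, fix an $\eta$-net of the unit sphere of $H_{y'}$ with at most $C\eta^{1-d}$ points. By~\eqref{eq:exact} and~\eqref{eq:H}, the bad event implies that some pair $(y',v')$ from these nets satisfies
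\[
\norm{(I-P_{y'})v'}\le C\eta\qquad\text{and}\qquad\norm{\Phi(y')^\top v'}\le C\eta.
\]
The first inequality is deterministic. When it holds, $\dd(v',H_p)\le(d+1)(C\eta+2\kappa)\le1/2$, so $\norm{U_p^\top v'}\ge1/2$. Since $\psi_p(y')=1$, the vector $\Phi(y')^\top v'$ is the sum of $B_p^\top U_p^\top v'$ and an independent vector. It therefore has a bounded density in $\R^{2d}$. The bad event thus has probability at most
\[
C\eta^{-d}\cdot\eta^{1-d}\cdot\eta^{2d}=C\eta,
\]
and the local lemma proves the claim.

With $G$ from Lemma~\ref{lem:whitney}, define $F(x,\xi)=G(x)+\Phi(x)\xi$ on the $\kappa/2$-neighborhood of $E$ in $\R^n\times\R^{2d}$. Its first two derivatives are bounded, and it vanishes on $E$. By~\eqref{eq:onto}, the differential $DF(y,0)=[\,I-P_y,\ \Phi(y)\,]$ is uniformly onto $\R^n$. So $M_0=F^{-1}(0)$ is a $2d$-germ, and
\[
\dd((v,0),T_yM_0)\le C\norm{DF(y,0)(v,0)}=C\norm{(I-P_y)v}.\qedhere
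\]
\end{proof}

\subsection{Germs of Curves and Surfaces}

\begin{proof}[Proof of Lemma~\ref{lem:germ} for $d'=d\le2$]
Let $\lambda_1(y)\ge\lambda_2(y)\ge\cdots$ be the eigenvalues of $P_y$. We first construct rank-$d$ orthogonal projectors $Q_y$ of $\R^{n+1}$ that are $C$-Lipschitz in $y\in E$, and whose range contains all eigenvectors of $P_y$ with eigenvalue above $0.99$.

If $\lambda_1(y)\le0.99$, then~\eqref{eq:exact} shows that $y$ is at distance at least $1/500$ from the rest of $E$. Any $Q_y$ will then do, and we ignore such points while constructing $Q$. For $d=1$, take the leading eigenprojector. It is Lipschitz by the Davis--Kahan theorem~\cite{DK}, since $\lambda_1-\lambda_2\ge0.98$.

For $d=2$, we have $\lambda_3\le0.505$. We let an auxiliary eigenvalue compete with $\lambda_2$, and use the fact that eigenvalue crossings have codimension two. Let $\chi$ be a smooth cutoff supported in $[0.7,0.9]$ and equal to $1$ on $[0.75,0.85]$. Let $e_y$ be a unit eigenvector for $\lambda_2(y)$. With the bumps at scale $\kappa$, put
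\[
\phi_y=0.8+\sum_p\psi_p(y)a_p,\qquad\sigma_y=\chi(P_y)\sum_p\psi_p(y)b_pe_p,\qquad\tilde P_y=\begin{pmatrix}P_y&\sigma_y\\\sigma_y^\top&\phi_y\end{pmatrix}.
\]
Here $a_p,b_p$ are independent and uniform in $[-c,c]$, with $c$ so small that both sums have norm at most $0.01$. Smooth compactly supported functions are operator Lipschitz, so $\tilde P_y$ is $C$-Lipschitz in $y$.

The vector $\sigma_y$ is a multiple of $e_y$. Hence $\tilde P_y$ has the eigenvalues $\lambda_1,\lambda_3,\lambda_4,\dots$, together with those of a $2\times2$ block with diagonal $(\lambda_2,\phi_y)$. The larger eigenvalue of the block is at least $0.79$, and the smaller is at most $0.81$. So the gap between the second and third eigenvalues of $\tilde P_y$ is at least
\[
\min\Bigl\{0.18,\ \sqrt{(\lambda_2(y)-\phi_y)^2+4\norm{\sigma_y}^2}\Bigr\}.
\]

Let the bad event at $p$ be that $|\lambda_2(y)-\phi_y|+\norm{\sigma_y}<\eta$ for some $y\in E\cap\B(p,\kappa)$. For $\eta\le0.01$, it can only occur if $\lambda_2\in[0.75,0.85]$ on all of this set. In that case~\eqref{eq:flat} shows that the set projects $2$-bi-Lipschitzly to the leading eigenline of $P_p$. It therefore has an $\eta$-net of at most $C/\eta$ points. At each net point $y$, we have $\psi_p(y)=1$, and $|\langle e_y,e_p\rangle|\ge1/2$ by Davis--Kahan. So $(\phi_y,\langle\sigma_y,e_y\rangle)$ has a bounded density in $\R^2$, and the bad event has probability at most $C\eta^{-1}\eta^2$.

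By the local lemma, some outcome makes the gap at least a constant everywhere. Take for $Q_y$ the projector onto the two leading eigenvectors of $\tilde P_y$. It is Lipschitz. Eigenvectors of $P_y$ with eigenvalue above $0.99$ remain eigenvectors of $\tilde P_y$, so they lie in its range.

In both cases, $\norm{(I-Q_y)v}\le100\norm{(I-P_y)v}$ for $v\in\R^n$. So Lemma~\ref{lem:whitney} applies to $(Q_y)$ and gives a map $G$. We now take a zero set of the type used in~\cite{FMN,FILN19}. With the bumps at a small constant scale $t$, let $Q(x)$ be the spectral projector of $\sum_p\psi_p(x)Q_p/\sum_p\psi_p(x)$ for the eigenvalues above $1/2$. For $x\in\B(y,t)$, it has rank $d$ and $\norm{Q(x)-Q_y}\le1/10$. Its first two derivatives are bounded, by Cauchy's formula.

Let $M_0=\{x:(I-Q(x))G(x)=0\}$. On $\B(y,t)$, this is the zero set of
\[
F_y(x)=(I-Q(y))(I-Q(x))G(x)\in\ker Q(y),
\]
because $I-Q(y)$ is injective on $\ker Q(x)$. The differential $DF_y(y)=(I-Q(y))(I-Q_y)$ is uniformly onto $\ker Q(y)$, and its kernel is the range of $Q_y$. So $M_0$ is the required $d$-germ.
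\end{proof}

\subsection{Closing a Germ}

\begin{proof}[Proof of Lemma~\ref{lem:close}]
Choose a constant $t\le\kappa$ so small that the following hold on each $\B(y,20t)$, $y\in E$:
\begin{itemize}
\item $DF_y$ is uniformly onto;
\item the tangent projector $\Pi_z$ of $M_0$ is $C$-Lipschitz in $z$, and is within $1/10$ of $\Pi_y$;
\item $\Pi_y$ is $2$-bi-Lipschitz on $M_0$.
\end{itemize}
All three follow from $\norm{DF_y(z)-DF_y(y)}\le Ct$. With the bumps at scale $t$, put
\[
b(z)=\sum_{p\in\cN_t}\psi_p(z)\ell_p(z),\qquad\ell_p(z)=a_p+\langle v_p,z-p\rangle/t,
\]
where $a_p$ is uniform in $[2,3]$ and $v_p$ is uniform in the ball of radius $1/3$ of $T_pM_0$. On the support of $\psi_p$ we have $1\le\ell_p\le4$. So $b\ge1$ within distance $t$ of $E$, and $b=0$ outside the balls $\B(p,3t)$. The first two derivatives of $b$ are bounded.

We claim that for a small constant $\eta$, some outcome satisfies
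\begin{equation}\label{eq:regular}
|b(z)-1/2|+\norm{\Pi_z\nabla b(z)}\ge\eta\qquad\text{for all }p\in\cN_t\text{ and }z\in M_0\cap\B(p,3t).
\end{equation}
If this fails for $p$, the left side is at most $C\eta$ at some point $z$ of a fixed $\eta$-net of $M_0\cap\B(p,3t)$. The net has at most $C\eta^{-d'}$ points. At such a $z$ we have $b(z)\ge1/4$, which requires $\psi_{p'}(z)\ge c$ for some $p'$. Condition on the variables attached to all other points. Up to a translation, $(b(z),\Pi_z\nabla b(z))$ then equals
\[
\bigl(\psi_{p'}\ell_{p'},\ \ell_{p'}\Pi_z\nabla\psi_{p'}+\psi_{p'}\Pi_zv_{p'}/t\bigr),
\]
evaluated at $z$. This is a triangular linear function of $(\ell_{p'}(z),v_{p'})$ with determinant at least $c$ in absolute value. So it has a bounded density in dimension $d'+1$. The failure probability is at most $C\eta^{-d'}\eta^{d'+1}$, and the local lemma proves the claim.

Let $\Theta$ be smooth and nondecreasing, with $\Theta(b)=b-1/2$ for $b\le5/8$ and $\Theta(b)=1/4$ for $b\ge1$. Define
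\[
M'=\{(z,u)\in M_0\times\R:(u+1/2)^2=\Theta(b(z))\}.
\]
This set is contained in the union of the sets $(M_0\cap\B(p,3t))\times[-1,0]$, and is compact. Near each point of $E$ it coincides with $M_0\times\{0\}$.

Over $\B(p,20t)$, it is the zero set of $\mathcal F=(F_p(z),(u+1/2)^2-\Theta(b(z)))$, whose first two derivatives are bounded for bounded $u$. At a point of $M'$, either $|u+1/2|\ge c$, or $|b-1/2|\le\eta/2$. In the second case $\Theta'(b)=1$ and $\norm{\Pi_z\nabla b}\ge\eta/2$, by~\eqref{eq:regular}. In both cases the last component of $\mathcal F$ has derivative at least $c$ along a unit vector of $\ker DF_p\times\R$. So $D\mathcal F$ is uniformly onto along $M'$, and $M'$ is a $d'$-manifold.

For $m,m'\in M'$ at distance at most $t$, Taylor's formula gives
\[
\dd(m'-m,T_mM')\le C\norm{D\mathcal F(m)(m'-m)}\le C\norm{m'-m}^2.
\]
The bound by $C\norm{m'-m}^2$ is trivial for more distant pairs. By~\eqref{eq:federer}, the reach is at least a constant $c_1$.

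Finally, $|\cN_t|\le CK$ by Lemma~\ref{lem:thin}(iv), and each set $(M_0\cap\B(p,3t))\times[-1,0]$ is covered by $C$ balls of radius $c_1/8$. Lemma~\ref{lem:reach}(iii) then bounds the volume of $M'$ by $CK$.
\end{proof}

\section{Quantization Routine}\label{app:quant}

\begin{proof}[Proof of Theorem~\ref{thm:quant}]
Put $\mu=\eps/k$. Consider the scales $t=2^j\sqrt\eps$, $j\ge0$, up to the first one that is at least $2$.

\emph{Finding heavy balls.} Fix a scale $t$ and a point $a\in\B(0,1)$ with $D(\B(a,t))\ge\mu$. Let
\[
h(x)=\lfloor\langle g,x\rangle/(10t)+\theta\rfloor\bmod2,
\]
with $g$ standard Gaussian and $\theta$ uniform in $[0,1]$. Then $\Pr[h(x)\ne h(a)]=\mathbb E\,\dd(Z,2\mathbb Z)$, where $Z$ is a centered Gaussian with standard deviation $\norm{x-a}/(10t)$. This probability is at most $0.1$ if $\norm{x-a}\le t$. It is at least $0.3$ if $\norm{x-a}\ge10t$, because $\dd(Z,2\mathbb Z)\ge(1-\cos\pi Z)/\pi$.

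Take $m$ independent such functions, which split $\R^n$ into $2^m$ buckets. Let $\beta=\mu\,0.9^m/2$. Choose the least $m$ with $0.7^m\le t\beta^2/2$. Since $0.7<0.9^2$, we have $m=O(\log(2k/\eps))$.

In the bucket of $a$, let $X$ be the mass within distance $t$ of $a$, and let $Y$ be the mass beyond distance $10t$. Then $\mathbb EX\ge2\beta$ and $X\le1$, so $\Pr[X\ge\beta]\ge\beta$. By Markov's inequality, $\Pr[Y>t\beta]\le\beta/2$. Hence, with probability at least $\beta/2$, the bucket has mass at least $\beta$ and its mean is within $10t+2Y/X\le12t$ of $a$.

Query the mass and the $n$ first moments of every bucket, with tolerance at most $ct\beta/\sqrt n$. Whenever the estimated mass is at least $\beta/2$, add the estimated mean, projected onto $\B(0,1)$, to a set $\hat S$ that initially contains $0$. Repeat $\lceil2\beta^{-1}\log(k/\alpha)\rceil+1$ times at each scale. With probability at least $1-\alpha/k$, we get $\dd(a,\hat S)\le13t$.

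\emph{Loss of $\hat S$.} Suppose that $\cL(S,D)\le4\eps$ with $|S|\le k$. Projecting $S$, we may assume $S\subseteq\B(0,1)$. For $a\in S$, let $t_a$ be the least scale with $D(\B(a,t_a))\ge\mu$. With probability at least $1-\alpha$, we have $\dd(a,\hat S)\le13t_a$ for all $a\in S$.

The balls $\B(a,t_a/2)$ with $t_a>\sqrt\eps$ have total mass at most $\eps$, so they contribute at most $4\eps$ to the loss. Any other $x$, with nearest point $a\in S$, has $t_a\le\max\{\sqrt\eps,2\norm{x-a}\}$. Thus $\dd(x,\hat S)\le27\dd(x,S)+13\sqrt\eps$. It follows that $\cL(\hat S,D)\le C\eps$.

\emph{Second round.} Estimate $\cL(\hat S,D)$ within $\eps$, and reject if the estimate exceeds $(C+1)\eps$. Otherwise query the masses of the Voronoi cells of $\hat S$ with tolerance $c\eps/|\hat S|$. Clip and normalize them into a distribution $\tilde D$ on $\hat S$. It is within total variation $\eps$ of the image of $D$ under the nearest point map. Therefore $W_2(D,\tilde D)\le\cL(\hat S,D)^{1/2}+2\sqrt\eps\le C\sqrt\eps$.
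\end{proof}

\section{Lower Bounds for Parity Systems}\label{app:parity}

Fix $s\ge1$. A \emph{parity system} consists of variables $v$, a probability distribution $\omega$ on them, and constraints on assignments $v\mapsto q(v)\in\F$. There are two kinds of constraints.
\begin{itemize}
\item An \emph{anchor} is a variable $v$. It is satisfied, both weakly and strongly, if $q(v)=1$.
\item A \emph{cube} is a family of variables $(v_t)_{t\in\F^{s+1}}$, with repetitions allowed. It is \emph{strongly} satisfied if $t\mapsto q(v_t)$ is affine, and \emph{weakly} satisfied if $\sum_tq(v_t)=0$.
\end{itemize}
We require each variable to occur between $1$ and $B=2^{s+2}$ times. The \emph{size} $m$ is the number of variables plus the number of constraints. The \emph{cost} of $q$ is $\omega\{v:q(v)=1\}$.

\begin{lemma}\label{lem:parity}
For every rational $\delta\in(0,1/2)$, there is $\gamma>0$ such that it is NP-hard to distinguish between:
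\begin{description}
\item[Yes:] some assignment of cost at most $\delta$ strongly satisfies all constraints;
\item[No:] every assignment that weakly satisfies all but $\gamma m$ constraints has cost more than $2^{-s-3}$.
\end{description}
\end{lemma}

\begin{proof}
We use Label Cover in the following form~\cite{ALMSS,Raz,Feige}. For each $\theta>0$, there are a finite alphabet $\Sigma$ and a bound $\Delta$ for which the following is NP-hard. We are given a biregular bipartite graph with degrees at most $\Delta$, and a map $\pi_e:\Sigma\to\Sigma$ for each edge $e=(a,b)$. We must distinguish whether some labeling $\sigma$ satisfies $\pi_e(\sigma_a)=\sigma_b$ on all edges, or every labeling does so on at most a fraction $\theta$ of them. We take $R=\lceil(2\delta)^{-s}\rceil$ and $\theta=1/(4s^2R)$, and may assume $|\Sigma|>s$.

\emph{Construction.} For each vertex $a$ and each $\eta\in\F^\Sigma$, create a variable $(a,\eta)$. Write $q_a(\eta)$ for its value. Impose:
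\begin{enumerate}
\item for each vertex, all cubes $t\mapsto\eta+\sum_it_ie_{\sigma_i}$, where $\sigma_1,\dots,\sigma_{s+1}$ are distinct labels and $e_\sigma$ denotes a basis vector;
\item for each right vertex $b$, the anchor $q_b(1,\dots,1)=1$;
\item for each edge $e=(a,b)$ and each $\eta$, the equality $q_a(\eta\circ\pi_e)=q_b(\eta)$.
\end{enumerate}
An equality $q(v)=q(v')$ is encoded by the cube with $v_0=v$ and $v_t=v'$ for $t\ne0$. Its weak and strong forms both amount to the equality. Let $\mu_\delta$ be the law on $\F^\Sigma$ with independent Bernoulli$(\delta)$ coordinates. Let $\omega$ pick a uniform left vertex and $\eta\sim\mu_\delta$.

To bound occurrences, replace each variable by one copy per occurrence. Link the copies in a path by equalities, and put the weight on the first copy. The size is at most a constant, depending on $s$ and $\delta$, times the number of edges.

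\emph{Completeness.} A labeling that satisfies all edges gives the assignment $q_a(\eta)=\eta_{\sigma_a}$. It strongly satisfies all constraints and has cost $\delta$.

\emph{Soundness.} Suppose that $q$ has cost at most $2^{-s-3}$ and weakly satisfies all but $\gamma m$ constraints. Call an edge \emph{clean} if its constraints and those of its endpoints, including the paths of copies, are weakly satisfied. A violated constraint affects at most $\Delta$ edges, so for small $\gamma$ at least $3/4$ of the edges are clean. Call a left vertex $a$ \emph{light} if $\mu_\delta\{q_a=1\}\le2^{-s-1}$. At least $3/4$ of the left vertices are light. So at least half of the edges $(a,b)$ are clean with $a$ light. For such an edge, the first family of constraints says that $q_a$ and $q_b$ are multilinear polynomials of degree at most $s$.

We claim that $q_a$ has no constant term, and no $R$ monomials on disjoint sets of variables. To see this, sample $\mu_\delta$ by keeping each coordinate with probability $2\delta$, drawing the kept coordinates uniformly, and setting the others to zero. If the claim failed, then with probability at least $1-e^{-1}>1/2$ all variables of some monomial would be kept. The restriction of $q_a$ would then be a nonzero polynomial of degree at most $s$. Such a polynomial equals $1$ with probability at least $2^{-s}$, which contradicts lightness.

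So a maximal disjoint family of monomials of $q_a$ uses a set $J_a$ of at most $sR$ labels, and $J_a$ meets every monomial. Hence $q_a(\eta)=0$ whenever $\eta$ vanishes on $J_a$.

The anchor gives $q_b\ne0$. A minimal monomial of $q_b$ provides a set $I_b$ with $|I_b|\le s$ and $q_b(\mathbf 1_{I_b})=1$. Then $q_a(\mathbf 1_{I_b}\circ\pi_e)=1$, so $\pi_e(J_a)$ meets $I_b$. Draw labels uniformly from the sets $J_a$ and $I_b$. The expected fraction of satisfied edges is at least $1/(2s^2R)>\theta$.
\end{proof}

\section{Lower Bounds for Manifold Testing}\label{app:hard}

Fix $d\ge4$. Let $\ell=\nu(d-2)$, and write $d-2=\sum_{l=1}^\ell(s_l+1)$, where each $s_l+1$ is a power of two. Put
\[
s=\sum_ls_l=d-2-\ell\ge1,\qquad A=\prod_{l=1}^\ell\R\mathrm P^{s_l}.
\]
Let $\Gamma\subseteq A\times\R^{s+\ell}$ be the sum of the $\ell$ tautological line bundles. Cohomology has coefficients in $\F$, and $w$ is the total Stiefel--Whitney class~\cite{MS}. Let $a_l$ be the first Stiefel--Whitney class of the $l$-th line bundle. Since each $s_l+1$ is a power of two,
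\begin{equation}\label{eq:sw}
w(TA)=\prod_l(1+a_l)^{s_l+1}=1,\qquad\langle w(\Gamma)^{-1},[A]\rangle=\Bigl\langle\prod_la_l^{s_l},[A]\Bigr\rangle=1.
\end{equation}
For a vector bundle $N$ over $A$, define the bit
\[
q(N)=\langle w(N)\,w(\Gamma)^{-1},[A]\rangle.
\]
If $N$ has rank at most $s+\ell-1$ and contains a copy of $\Gamma$, then $q(N)=0$. Indeed, $q(N)=\langle w_s(N/\Gamma),[A]\rangle$, and $N/\Gamma$ has rank less than $s$.

\subsection{Two Cobordisms}
We use the following theorem of Conner and Floyd~\cite[Theorem 17.2]{CF}. Let $Y$ be a closed smooth manifold, and let $f$ map $Y$ to a CW complex with finite skeleta. Suppose that $\langle w_I\,f^*\theta,[Y]\rangle=0$ for every cohomology class $\theta$ and every monomial $w_I$ in the Stiefel--Whitney classes of $Y$. Then $Y$ bounds a compact smooth manifold over which $f$ extends. Below we always have $w(TY)=1$, so only $\langle f^*\theta,[Y]\rangle$ needs to be checked.

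\begin{lemma}[Cube]\label{lem:cube}
There is a compact smooth $(s+1)$-manifold $W$ whose boundary consists of copies $A_t$ of $A$, $t\in\F^{s+1}$, such that:
\begin{enumerate}[label=(\roman*)]
\item for each affine $\beta:\F^{s+1}\to\F$, some rank-$\ell$ bundle $L_\beta$ over $W$ restricts on $A_t$ to $\Gamma$ if $\beta(t)=1$, and to the trivial bundle if $\beta(t)=0$;
\item every bundle $N$ over $W$ satisfies $\sum_tq(N|_{A_t})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_0=1$. Map $A_t$ to $(\R\mathrm P^\infty)^{(s+2)\ell}$ by the classes $t_ia_l$, for $0\le i\le s+1$ and $1\le l\le\ell$. A monomial of degree $s$ in the generators pulls back to a fixed class times a monomial in $t$. This monomial omits one of $t_1,\dots,t_{s+1}$, so its sum over $t$ vanishes. Hence $\bigsqcup_tA_t$ bounds a manifold $W$ that carries classes $x_{il}\in H^1(W)$ restricting to $t_ia_l$.

For $\beta(t)=\sum_i\beta_it_i$, let $L_\beta$ be the sum over $l$ of the line bundles with classes $\sum_i\beta_ix_{il}$. This proves (i). With $\beta\equiv1$, the sum in (ii) is $\langle w(N)w(L_\beta)^{-1},[\partial W]\rangle$. It vanishes because the class extends over $W$.
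\end{proof}

\begin{lemma}[Anchor]\label{lem:anchor}
There is a compact smooth $(s+2)$-manifold $Z$ with boundary $A\times S^1$, such that every bundle $N$ over $Z$ satisfies $q(N|_{A\times\{\mathrm{pt}\}})=1$.
\end{lemma}

\begin{proof}
Let $u$ generate $H^1(S^1)$, and let $x$ range over a homogeneous basis of $\bigoplus_{k<s}H^k(A)$. Map $Y=A\times S^1$ to $\prod_xK(\F,\deg x+1)$ by the classes $xu$.

The cohomology of the target is generated, as an algebra, by the fundamental classes and their iterated Steenrod squares~\cite{Serre}. These pull back to multiples of $u$, so products of two or more of them pull back to zero. The fundamental classes have degree at most $s$, so a generator of degree $s+1$ has the form $\mathrm{Sq}^iy$ with $i>0$. Its pullback vanishes by Wu's formula, because $w(TY)=1$ makes the Wu classes of $Y$ trivial. Hence $Y$ bounds a manifold $Z$ over which all the classes $xu$ extend.

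For $1\le i\le s$ and $x\in H^{s-i}(A)$, it follows that
\[
\langle w_i(N)\,x,[A\times\{\mathrm{pt}\}]\rangle=\langle w_i(N)\,xu,[\partial Z]\rangle=0.
\]
So only $w_0(N)=1$ contributes to $q$, and~\eqref{eq:sw} gives $q=1$.
\end{proof}

\subsection{From Parity Systems to Point Clouds}

\paragraph{Gluing.}
Given a parity system of size $m$, take the following $m$ \emph{pieces}, all of dimension $s+2$:
\begin{itemize}
\item a copy of $W\times S^1$ for each cube;
\item a copy of $Z$ for each anchor;
\item a \emph{wire} $A\times S_k$ for each variable with $k$ occurrences, where $S_k$ is the $2$-sphere minus $k$ open discs.
\end{itemize}
Each occurrence of a variable corresponds to one boundary component $A\times S^1$ of its wire and one of a constraint piece. Glue these two by the identity, using fixed collars. The result is a closed smooth manifold $X$ of dimension $s+2=d-\ell$. In the wire of $v$, fix a \emph{core} $A_v=A\times\{o\}$ away from the collars.

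\paragraph{Embedding.}
For a piece $b$, let $O_b$ be its union with the adjacent open collars of its neighbors. We take the collars disjoint, so that each point lies in at most two sets $O_b$. For each of the finitely many types of pieces, fix a smooth embedding $\iota_b$ of $O_b$ into a Euclidean space. Fix also a smooth cutoff $\chi_b$, compactly supported in $O_b$ and equal to $1$ on $b$. Giving each piece its own block of coordinates, define
\[
\iota=c_0\,\bigl(\chi_b,\ \chi_b\iota_b\bigr)_b,
\]
with a constant $c_0$ such that $\norm\iota\le1/2$. This map is an embedding, since it determines $\iota_b$ wherever $\chi_b>0$. We identify $X$ with its image.

Give each piece a second block of coordinates, of large constant dimension, and add one last coordinate. The total dimension is $n=\Theta(m)$. For a variable $v$ and $\xi\in\R^{s+\ell}$, let $\xi^v$ be the copy of $\xi$ in the second block of the wire of $v$.

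Up to a permutation of coordinates, there are only finitely many possibilities for $\iota|_{O_b}$. This finite list depends on $d$ only, and in particular not on the parameter $\delta$ of Lemma~\ref{lem:parity}.

\begin{lemma}\label{lem:yes}
There are $\rho,C>0$, depending on $d$ only, such that the following holds. If $q$ strongly satisfies all constraints, then some $M\in\cM^d(Cm,\rho)$ in the unit ball contains $X$, and satisfies
\[
\dd(x+h\xi^v,M)\le4h^2
\]
for all $h>0$, all $v$ with $q(v)=0$, all $x\in A_v$, and all unit $\xi\in\Gamma_x$.
\end{lemma}

\begin{proof}
We define a rank-$\ell$ bundle $L$ over $X$ piece by piece. On the wire of $v$, pull back $\Gamma$ if $q(v)=0$, and take the trivial bundle if $q(v)=1$. On a cube piece, pull back $L_\beta$ for the affine function $\beta(t)=1+q(v_t)$. On an anchor piece, take the trivial bundle. These bundles are isomorphic along the glued boundaries. We fix the isomorphisms once for each of the finitely many local models.

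For each model, fix also a fiberwise linear injection $\jmath_b$ of $L|_{O_b}$ into the second block of $b$. On wires with $q(v)=0$, take $\jmath_b(\xi)=\xi^v$. The map $(\chi_b\jmath_b)_b$ realizes each fiber $L_x$ as an $\ell$-plane in the second blocks. For $x\in A_v$ with $q(v)=0$, this plane is $\{\xi^v:\xi\in\Gamma_x\}$. Using the last coordinate $u$, put
\[
M=\{(x,\xi,u):x\in X,\ \xi\in L_x,\ \norm\xi^2+(u-1/8)^2=1/64\}.
\]
This is an $\ell$-sphere bundle over $X$. It is thus a $d$-manifold, lies in the unit ball, and contains $X$. The distance in the statement is at most $\sqrt{h^2+1/64}-1/8\le4h^2$.

Up to a permutation of coordinates, the part of $M$ over $O_b$ is one of finitely many smooth embedded submanifolds. So the volume is at most $Cm$. If $p\in M$ lies over $b$ and $p'\in M$ is within $c_0/2$ of $p$, then $p'$ lies over the compact set $\{\chi_b\ge1/2\}$. The ratio $\dd(p'-p,T_pM)/\norm{p'-p}^2$ is bounded on compact subsets of each of the finitely many models. For more distant pairs it is at most $2/c_0$. Now apply~\eqref{eq:federer}.
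\end{proof}

\subsection{Proof of the Lower Bound}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Take $\rho\le1$ and $V=Cm$ from Lemma~\ref{lem:yes}, and let $\rho'=\rho/C_*$. We choose three small rational constants in the following order:
\[
\zeta=\zeta(d,C_*),\qquad\delta=\delta(d,C_*,\zeta),\qquad h=h(d,C_*,\zeta,\delta)\le\zeta.
\]
Let $\gamma$ be given by Lemma~\ref{lem:parity} for this $\delta$, and set $\eps=\delta h^2$.

\emph{The distribution.} For each piece $b$, fix a $\zeta$-net of $\operatorname{supp}\chi_b\subseteq X$. Fix also a $\zeta$-net $\mathcal S$ of $\{(x,\xi):x\in A_v,\ \xi\in\Gamma_x,\ \norm\xi=1\}$ that is stable under $\xi\mapsto-\xi$. We use the same $\mathcal S$ for every $v$. All these nets have at most $n_0=n_0(d,\zeta)$ points. The \emph{marker} of $v$ is the set $\{x+h\xi^v:(x,\xi)\in\mathcal S\}$.

With probability $1/2$, the distribution $D$ picks a uniform piece and a uniform point of its net. With probability $1/2$, it picks $v\sim\omega$ and a uniform point of its marker. Every point is rounded to rational coordinates with error at most $h^2$. The nonzero coordinates come from a fixed finite table, so $D$ is computed in polynomial time.

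\emph{Yes instances.} Let $M$ be given by Lemma~\ref{lem:yes}. After rounding, net points are within $h^2$ of $M$. Markers with $q(v)=0$ are within $5h^2$. The other markers have weight at most $\delta$ and are within $h+h^2$. So for small $h$,
\[
\cL(M,D)\le\tfrac12h^4+\tfrac12\bigl(25h^4+\delta(h+h^2)^2\bigr)\le\eps.
\]

\emph{No instances.} Suppose that $M'$ has reach at least $\rho'$, dimension at most $2d-3-\ell$, and loss at most $C_*\eps$. Call a piece \emph{good} if all rounded points of its net are within $\zeta$ of $M'$. Call a variable \emph{captured} if all rounded points of its marker are within $h/20$ of $M'$. By Markov's inequality,
\[
\#\{\text{pieces not good}\}\le\frac{2n_0C_*\delta h^2}{\zeta^2}\,m,\qquad\omega\{v\text{ not captured}\}\le800\,n_0C_*\delta.
\]
Choose $\delta$ so that the second bound is at most $2^{-s-3}$. Then choose $h$ so that the first is at most $\gamma m/B$.

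If $b$ is good, all of $\operatorname{supp}\chi_b$ is within $3\zeta<\rho'$ of $M'$. So $f=\pi_{M'}$ is defined and continuous on the union $X_g$ of the good pieces. Write $T'_x=T_{f(x)}M'$. We show that $T'$ nearly contains the directions exhibited by the data.

First let $x$ lie in a good piece $b$, and let $e\in T_xX$ be a unit vector. Since there are finitely many local models, for small $\zeta$ some $x'\in\operatorname{supp}\chi_b$ satisfies $\norm{x'-x-\sqrt\zeta\,e}\le C\zeta$. Applying~\eqref{eq:federer} to $f(x)$ and $f(x')$ gives
\[
\dd(e,T'_x)\le C\sqrt\zeta/\rho'\le1/5.
\]

Next let $v$ be captured with a good wire. Let $x\in A_v$, let $\xi\in\Gamma_x$ be a unit vector, and let $(x',\xi')\in\mathcal S$ be within $\zeta$ of $(x,\xi)$. There are points $p_\pm\in M'$ within $h/10$ of $x'\pm h\xi'^v$. By~\eqref{eq:federer}, $\dd(\xi'^v,T_{p_+}M')\le1/10+3h/\rho'$. Since $\norm{p_+-f(x)}\le C\zeta$, Lemma~\ref{lem:reach}(i) gives
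\[
\dd(\xi^v,T'_x)\le1/10+C\zeta/\rho'\le1/5.
\]
Both final inequalities hold once $\zeta$ is small in terms of $d$ and $C_*$.

The first estimate shows that orthogonal projection embeds $TX$ in $T'$ over $X_g$. The quotient bundle $N=T'/TX$ has rank at most
\[
(2d-3-\ell)-(d-\ell)=s+\ell-1.
\]
The vectors $\xi^v$ are orthogonal to $TX$. So the two estimates together show that, over the core of a captured variable with a good wire, projection embeds $TX\oplus\Gamma$ in $T'$. Hence $N|_{A_v}$ contains a copy of $\Gamma$, and $q(N|_{A_v})=0$.

Define $q(v)=q(N|_{A_v})$ if the wire of $v$ is good, and $q(v)=0$ otherwise. Then $q$ vanishes on all captured variables, so its cost is at most $2^{-s-3}$.

Since $S_k$ is connected, $N$ has the same bit on every slice $A\times\{\mathrm{pt}\}$ of a good wire. By Lemmas~\ref{lem:cube}(ii) and~\ref{lem:anchor}, a constraint is therefore weakly satisfied whenever its piece and all its wires are good. A piece that is not good affects at most $B$ constraints. So at most $\gamma m$ constraints are violated. This contradicts the No case of Lemma~\ref{lem:parity}.
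\end{proof}

\end{document}
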